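\documentclass[11pt,oneside]{amsart}
\usepackage{amsmath,amssymb,mathtools,fullpage}
\usepackage[colorlinks=true,linkcolor=blue,citecolor=blue]{hyperref}

\newcommand{\dd}{\mathrm{d}}
\newcommand{\bw}{\mathbf{w}}
\newcommand{\bv}{\mathbf{v}}
\newcommand{\cR}{\mathcal{R}}
\DeclareMathOperator{\supp}{supp}
\DeclareMathOperator{\sgn}{sgn}
\DeclareMathOperator{\dist}{dist}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{remark}
\newtheorem{example}[theorem]{Example}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\begin{document}

\title[]{The support of Dunkl translations for arbitrary finite reflection groups}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We locate the support of the distributions that linearize the product of two Dunkl kernels, for every finite reflection group, crystallographic or not. For every non-negative multiplicity, the support satisfies the Horn inequalities given by Schubert calculus in the coinvariant algebra. For all positive multiplicities outside a proper analytic set, the symmetrized support is the whole Horn cone. For non-crystallographic groups, the best previous bound for general multiplicities was a spherical shell. The proof is an induction on the rank, based on the differential system satisfied by the Dunkl kernel, and it uses no Lie group, building or lattice.
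\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

Dunkl theory deforms Euclidean Fourier analysis by means of a finite reflection group $W$ and a parameter $k$, called the multiplicity. For a few values of $k$ it describes radial analysis on the tangent space of a symmetric space. However, it makes sense for every $k\geq0$, and also for the groups $H_3$, $H_4$ and $I_2(m)$, which in general are not Weyl groups.

Translations are the least understood part of the theory. They are defined only through the Dunkl transform, and it is an open problem to say where a point $y$ is sent when it is translated by $x$. This problem was addressed in \cite{Tr02,AAS10}, and it is a recognized obstacle in the study of Dunkl convolutions \cite{Br23}. In the geometric cases, its symmetrized version is Horn's problem on the eigenvalues of a sum of matrices. We show that the solution of Horn's problem remains the right answer when there are no matrices to add.

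\subsection{Dunkl translations}
Let $V$ be a Euclidean space of dimension $n$ and $R\subset V$ a reduced root system, normalized by $|\alpha|^2=2$. We do not assume that $R$ is crystallographic. Let $W$ be the group generated by the reflections $s_\alpha$, and $V_0$ its fixed subspace. We fix positive roots $R_+$, with closed chamber $C$, length function $\ell$ and longest element $w_0$. The point of $Wx$ in $C$ is denoted by $x^+$.

A \emph{multiplicity} is a $W$-invariant function $k:R\to[0,\infty)$. The Dunkl operators are
$$
T_\eta=\partial_\eta+\sum_{\alpha\in R_+}k(\alpha)\langle\alpha,\eta\rangle\,\delta_\alpha,
\qquad
\delta_\alpha f(\xi)\coloneqq\frac{f(\xi)-f(s_\alpha\xi)}{\langle\alpha,\xi\rangle}.
$$
The Dunkl kernel $E(x,\cdot)$ is the analytic solution of $T_\eta f=\langle x,\eta\rangle f$ with $f(0)=1$. For $x,y\in V$ there is a unique compactly supported distribution $\gamma_{x,y}$ such that
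$$
E(x,\xi)E(y,\xi)=\langle\gamma_{x,y},E(\cdot,\xi)\rangle\quad\text{for all }\xi .
$$
The translate of a function $f$ by $x$ is $y\mapsto\langle\gamma_{x,y},f\rangle$. Averaging $\gamma_{x,y}$ over the three actions of $W$ gives a distribution $\gamma^W_{x,y}$. It linearizes the product of two Bessel functions $J(x,\xi)=|W|^{-1}\sum_wE(wx,\xi)$.

\subsection{The Horn cone}
Let $S=\mathbb R[V]$, and let $H$ be its quotient by the ideal generated by the invariants without constant term. Put $\Delta(\xi)=\prod_{\alpha\in R_+}\langle\alpha,\xi\rangle$. Composing the operators $\delta_\alpha$ along a reduced word for $w$ gives an operator $\delta_w$. The \emph{Schubert classes} $\sigma_w=\delta_{w^{-1}w_0}\Delta/|W|$ form a basis of $H$ \cite{Hi82}.

We call \emph{fundamental weight} a unit vector $\omega\in C\cap V_0^\perp$ orthogonal to all simple roots but one. Let $W_\omega$ be its stabilizer, with roots $R_\omega$, and let $W^\omega$ be the set of minimal representatives of $W/W_\omega$. We put $d_\omega=|R_+\setminus R_\omega|$. For $\bw=(w_1,w_2,w_3)\in W^3$ and $p=(a_1,a_2,a_3)\in V^3$, we write
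$$
\ell(\bw)=\sum_j\ell(w_j),\qquad \Phi_{\bw,\omega}(p)=\sum_j\langle a_j,w_j\omega\rangle .
$$
We say that $(\bw,\omega)$ is a \emph{Schubert datum} if $\bw\in(W^\omega)^3$, $\ell(\bw)=d_\omega$ and $\sigma_{w_1}\sigma_{w_2}\sigma_{w_3}\neq0$ in $H$. The \emph{Horn cone} of $W$ is
$$
\Gamma\coloneqq\big\{p\in C^3 \;\big|\; a_1+a_2+a_3\perp V_0,\ \ \Phi_{\bw,\omega}(p)\geq0\text{ for every Schubert datum}\big\}.
$$

\begin{theorem}\label{main}
Let $W$ be any finite reflection group.
\begin{enumerate}
\item For every multiplicity $k\geq0$ and all $x,y\in V$,
\begin{equation}\label{eqmain}
\supp\gamma_{x,y}\subset\big\{z\in V\;\big|\;(x^+,y^+,(-z)^+)\in\Gamma\big\}.
\end{equation}
\item There is a real analytic function $N$ on the set of positive multiplicities, non-zero at $k\equiv1$, with the following property. If $N(k)\neq0$, then for almost every $(x,y)$ the support of $\gamma^W_{x,y}$ is equal to the right hand side of \eqref{eqmain}.
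\end{enumerate}
\end{theorem}

When the roots form a single orbit, as for $H_3$ and $H_4$, the second part gives the exact support for all $k>0$ outside a discrete set. We do not know whether the exceptional set is always empty, and we say nothing about the sign of $\gamma^W_{x,y}$.

\subsection{Context and outline}

\subsubsection{Comparison to the literature}
In \cite{Tr02}, Trim\`eche proves that $\gamma_{x,y}$ is supported in the ball of radius $|x|+|y|$. In \cite[Theorem 5.1]{AAS10}, Amri, Anker and Sifi improve the ball to the shell $\big||x|-|y|\big|\leq|z|\leq|x|+|y|$. For crystallographic $W$ they also obtain three bounds on $z^+$ in the dominance order. Their proof goes through the trigonometric theory, which needs a lattice. To our knowledge this is the best published result for general $k$. The three bounds correspond to the simplest Schubert data, see Example~\ref{exAAS}.

When $W$ is the Weyl group of a compact Lie group, $\Gamma$ is the set of triples of adjoint orbits whose sum contains $0$. This is due to Klyachko \cite{Kl98} in type $A$, and to Berenstein--Sjamaar \cite{BS00} and Kapovich--Leeb--Millson \cite{KLM09} in general. It gives the support of $\gamma^W_{x,y}$ for $k\equiv1$, and our proof recovers that case. In \cite{BK11}, Berenstein and Kapovich show that for dihedral groups $\Gamma$ describes the triangles in thick Euclidean buildings. In \cite{BBO09}, Biane, Bougerol and O'Connell prove that $\gamma^W_{x,y}$ is a positive measure for $k\equiv1$ and any $W$, using continuous crystals.

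Several of our steps are analytic versions of arguments from symplectic geometry. Classes supported on a half-space kill the reduced volume in the work of Jeffrey--Kirwan \cite{JK95} and Tolman--Weitsman \cite{TW03}. Jumps across walls are expressed through Levi subgroups by Paradan \cite{Pa11}. The dimension count that singles out facets appears in the work of Ressayre \cite{Re10} and Vergne--Walter \cite{VW17}. The main new ingredient here is Proposition~\ref{analytic}, which replaces this geometry for general $W$ and $k$.

\subsubsection{Outline}
In Section~\ref{sec2} we collect the facts that we use, and we encode all the $\gamma_{x,y}$ in one distribution $K$ on $V^3$.

In Section~\ref{sec3} we study $k\equiv1$, where the kernel is elementary. We show that every parabolic subgroup produces points of the support, and that the support can only end on a Schubert hyperplane.

In Section~\ref{sec4} we prove, for any $k$, that $K$ is real analytic away from the triples produced by parabolic subgroups.

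In Section~\ref{sec5} we combine these results to prove Theorem~\ref{main}, and we give examples.

In Appendix~\ref{app} we construct a partition of unity used in Section~\ref{sec4}.

\section{Dunkl kernels and Schubert classes}\label{sec2}

\subsection{The triple kernel}
Put $\dd m=\prod_{\alpha\in R_+}|\langle\alpha,\xi\rangle|^{2k(\alpha)}\dd\xi$ and $e_x(\xi)=E(x,-i\xi)$. We use the following known facts.
\begin{enumerate}
\item[(D1)] $E$ is entire and symmetric, $T_\eta e_x=-i\langle x,\eta\rangle e_x$, and $e_x\circ s_\alpha=e_{s_\alpha x}$ \cite{Du91,Op93}. For $z\in V_{\mathbb C}$ and $\xi\in V$, we have $|e_z(\xi)|\leq e^{|\operatorname{Im}z||\xi|}$ \cite{Ro99}.
\item[(D2)] For a suitable $c>0$, the transform $\hat f(\xi)=c^{-1}\int f(x)e_x(\xi)\dd m(x)$ is an automorphism of the Schwartz space and is unitary on $L^2(\dd m)$. Its inverse is $g^\vee(x)=\hat g(-x)$, and $(T_\eta g)^\vee(x)=-i\langle x,\eta\rangle g^\vee(x)$ \cite{dJ93}.
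\item[(D3)] We have $\langle\gamma_{x,y},h(-\,\cdot)\rangle=c^{-1}\int\hat h\,e_xe_y\,\dd m$, and $\gamma_{x,y}$ is supported in the ball of radius $|x|+|y|$ \cite[Section 5]{AAS10}.
\item[(D4)] For $k\equiv1$, the function $\Delta(a)\Delta(\xi)J(a,i\xi)$ is a non-zero constant multiple of $\sum_w\sgn(w)e^{i\langle a,w\xi\rangle}$ \cite{Op93,BBO09}.
\item[(D5)] $E$ is holomorphic in $k$ for $\operatorname{Re}k>0$, where $|e_x(\xi)|\leq|W|^{1/2}$ for real $x,\xi$ \cite{Op93,dJ93}.
\end{enumerate}

We define a tempered distribution $K$ on $V^3$, symmetric in its three arguments, by
\begin{equation}\label{defK}
\langle K,\varphi\rangle\coloneqq\int_V\bigg(\int_{V^3}\varphi(x_1,x_2,x_3)\,e_{x_1}(\xi)e_{x_2}(\xi)e_{x_3}(\xi)\,\dd m^{\otimes3}\bigg)\dd m(\xi).
\end{equation}
Its average over $W^3$ is denoted by $K^W$. We say that $K$ is \emph{analytic} on an open set if it has there a real analytic density with respect to $\dd m^{\otimes3}$. By (D3),
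\begin{equation}\label{Kgamma}
\langle K,f\otimes g\otimes h\rangle=c^3\int\hat f\hat g\hat h\,\dd m=c^2\iint f(x)g(y)\langle\gamma_{x,y},h(-\,\cdot)\rangle\,\dd m(x)\dd m(y).
\end{equation}
In particular, $K$ vanishes wherever one of $|x_1|,|x_2|,|x_3|$ exceeds the sum of the other two.

The kernel $E$ is the usual exponential in the directions of $V_0$. Hence $K$ is the tensor product of a multiple of $\delta(x_1+x_2+x_3)$ on $V_0^3$ with the triple kernel of $V_0^\perp$. This reduces all our statements to the \emph{essential} case $V_0=0$.

\subsection{Double Schubert polynomials}
Recall from \cite{Hi82} that $S$ is free over $S^W$, that $\delta_{w_0}f=\Delta^{-1}\sum_w\sgn(w)f\circ w$, and that $(f,g)\mapsto\delta_{w_0}(fg)$ is a perfect pairing, both on $H$ and on $S$ over $S^W$. The next lemma is the Kostant--Kumar description of equivariant Schubert classes \cite{KK86}. We include a proof, since $W$ need not be crystallographic. We write $\leq$ for the Bruhat order.

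\begin{lemma}\label{double}
There are homogeneous polynomials $D_u(t,\xi)$ on $V^2$, of degree $\ell(u)$, such that:
\begin{enumerate}
\item $D_u(0,\cdot)$ represents $\sigma_u$;
\item $D_u(w\xi,\xi)=0$ unless $w\geq u$;
\item $D_u(u\xi,\xi)=\pm b_u(\xi)$, where $b_u(\xi)\coloneqq\prod_{\alpha\in R_+,\ u\alpha\notin R_+}\langle\alpha,\xi\rangle$;
\item if $u\in W^\omega$, then $D_u(t,\cdot)$ is $W_\omega$-invariant.
\end{enumerate}
\end{lemma}
\begin{proof}
Let $(f_i)$ and $(f_i^*)$ be dual homogeneous bases of $S$ over $S^W$. Duality says that the square matrices $(f_i(w\xi))_{i,w}$ and $(\sgn(w)f_i^*(w\xi)/\Delta(\xi))_{w,i}$ are inverse to each other. Multiplying them in the other order, we see that $\sum_if_i(w\xi)f_i^*(\xi)$ is $\Delta(\xi)$ for $w=1$, and zero otherwise. Thus $D_{w_0}(t,\xi)\coloneqq\sum_if_i(w_0t)f_i^*(\xi)$ satisfies (2) and (3). It satisfies (1) because $\delta_{w_0}D_{w_0}(0,\cdot)=1$.

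We set $D_u\coloneqq\delta_{u^{-1}w_0}D_{w_0}$, acting on $\xi$. Then (1) is clear. For a simple reflection $s=s_\alpha$, the polynomial $\delta_\alpha D_u$ is zero if $us>u$, which gives (4). If $us<u$ it equals $D_{us}$, so that
$$
D_{us}(w\xi,\xi)=\frac{D_u(w\xi,\xi)-D_u(ws\cdot s\xi,s\xi)}{\langle\alpha,\xi\rangle}.
$$
Each of the relations $w\geq u$ and $ws\geq u$ implies $w\geq us$. Moreover $b_u(s\xi)=-\langle\alpha,\xi\rangle b_{us}(\xi)$. Hence (2) and (3) follow by descending induction.
\end{proof}

If $w\geq u$, then $u\omega-w\omega$ is a non-negative combination of positive roots. Therefore, for $a$ in the open chamber $C^\circ$,
\begin{equation}\label{bruhat}
\langle a,w\omega\rangle\leq\langle a,u\omega\rangle,\quad\text{with equality only if }w\in uW_\omega .
\end{equation}

\section{Walls at multiplicity one}\label{sec3}

In this section $W$ is essential, $n\geq1$ and $\Omega\coloneqq(C^\circ)^3$. The function
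$$
I_a(\xi)\coloneqq\Delta(\xi)^{-1}\sum_{w\in W}\sgn(w)e^{i\langle a,w\xi\rangle}
$$
is entire and $W$-invariant in $\xi$. To a polynomial $F(t_1,t_2,t_3,\xi)$ we attach a distribution in $p=(a_1,a_2,a_3)$:
$$
\kappa_F\coloneqq\int_V\Delta(\xi)\,F(-i\partial_{a_1},-i\partial_{a_2},-i\partial_{a_3},\xi)\,I_{a_1}I_{a_2}I_{a_3}(\xi)\,\dd\xi .
$$
After pairing with a test function, the integrand is entire and rapidly decreasing on tubes. We can therefore move the contour to $V-i\eta$, with $\eta\in C^\circ$, and expand:
\begin{equation}\label{expand}
\kappa_F=\sum_{\bv\in W^3}\sgn(\bv)\int_{V-i\eta}\frac{F(v_1\xi,v_2\xi,v_3\xi,\xi)}{\Delta(\xi)^2}\,e^{i\sum_j\langle a_j,v_j\xi\rangle}\,\dd\xi .
\end{equation}
Each term is independent of $\eta$. Replacing $\eta$ by $\eta+s\omega$ and letting $s\to+\infty$, we find that
\begin{equation}\label{halfspace}
\text{the term indexed by $\bv$ vanishes on the half-space }\{\Phi_{\bv,\omega}<0\}.
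\end{equation}

We put $\kappa\coloneqq\kappa_\Delta$, and $\kappa\coloneqq1$ in rank zero. By (D4), for $k\equiv1$ we have
\begin{equation}\label{Kkappa}
K^W=\mathrm{const}\cdot\Delta(a_1)\Delta(a_2)\Delta(a_3)\,\kappa ,
\end{equation}
with a non-zero constant. The inverse Fourier--Laplace transform of $1/\Delta$ is, up to a constant, the convolution of the Lebesgue measures on the rays spanned by the positive roots. These roots span $V$, so \eqref{expand} shows that $\kappa$ is a locally integrable function. It is not zero on $\Omega$, because it is skew in each variable and $K^W$ pairs positively with the Gaussian.

\subsection{Schubert inequalities}

\begin{lemma}\label{reduce}
Let $F$ be homogeneous of degree $|R_+|+r$. If $r<0$, then $\kappa_F=0$. If $r\geq0$, then $\kappa_F=P\kappa$ for a differential operator $P$ with constant coefficients. For $r=0$, this operator is the number $|W|^{-1}\delta_{w_0}F(0,0,0,\cdot)$.
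\end{lemma}
\begin{proof}
Changing $\xi$ into $w\xi$ and averaging over $w$ replaces $F$ by $|W|^{-1}\Delta\,\delta_{w_0}F$. The polynomial $\delta_{w_0}F$ is homogeneous of degree $r$ and $W$-invariant in $\xi$. It remains to note that $q(\xi)I_a=q(-i\partial_a)I_a$ for every invariant polynomial $q$.
\end{proof}

\begin{corollary}\label{necessary}
We have $\Omega\cap\supp\kappa\subset\Gamma$. In particular, $\Gamma$ has non-empty interior.
\end{corollary}
\begin{proof}
Let $(\bw,\omega)$ be a Schubert datum. Since the pairing on $H$ is perfect, there is a homogeneous $g\in S$ such that $F=g(\xi)\prod_jD_{w_j}(t_j,\xi)$ has degree $|R_+|$ and $\delta_{w_0}F(0,0,0,\cdot)\neq0$. Then $\kappa_F$ is a non-zero multiple of $\kappa$.

By Lemma~\ref{double}, only the terms with $v_j\geq w_j$ for all $j$ occur in \eqref{expand}. By \eqref{bruhat} and \eqref{halfspace}, they all vanish on $\Omega\cap\{\Phi_{\bw,\omega}<0\}$. The last assertion holds because $\kappa$ is a non-zero function on $\Omega$.
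\end{proof}

\subsection{Local structure at a wall}
Let $\omega$ be a fundamental weight. The group $W_\omega$ is essential on $\omega^\perp$, and we call $\kappa^\omega$ its function $\kappa$. For $\bw\in(W^\omega)^3$ and $p\in\Omega$, we put $y_j=w_j^{-1}a_j$. Let $y_j'$ be the projection of $y_j$ to $\omega^\perp$. It lies in the open chamber of $W_\omega$. We say that $p$ \emph{lies on the wall} $(\bw,\omega)$ if
$$
\Phi_{\bw,\omega}(p)=0\qquad\text{and}\qquad y'\coloneqq(y_1',y_2',y_3')\in\supp\kappa^\omega .
$$

\begin{proposition}\label{wall}
Suppose that $p$ lies on the wall $(\bw,\omega)$. Then:
\begin{enumerate}
\item $p\in\supp\kappa$;
\item $\ell(\bw)\geq d_\omega$, and if equality holds then $(\bw,\omega)$ is a Schubert datum;
\item if $\kappa$ vanishes near $p$ on the side $\Phi_{\bw,\omega}>0$, then $\ell(\bw)\geq2d_\omega$.
\end{enumerate}
\end{proposition}
\begin{proof}
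We abbreviate $\Phi=\Phi_{\bw,\omega}$, $\ell=\ell(\bw)$ and $d=d_\omega$. Write $\Delta=\Delta_\omega\Delta_U$, where $\Delta_\omega$ is the product of the positive roots of $W_\omega$. The factor $\Delta_U$ is $W_\omega$-invariant. Consider
$$
u\coloneqq\kappa_F,\qquad F=\Delta_\omega(\xi)\prod_jD_{w_j}(t_j,\xi),\qquad\deg F=|R_+|+\ell-d .
$$
As in the previous proof, $u$ vanishes on $\Omega\cap\{\Phi<0\}$. By the equality case of \eqref{bruhat}, only the terms with $v_j=w_js_j$, $s_j\in W_\omega$, survive in \eqref{expand} near $p$.

For $s\in W_\omega$, Lemma~\ref{double} gives $D_{w_j}(w_js\xi,\xi)=\pm b_{w_j}(s\xi)$, with a sign independent of $s$. Put $I^\omega_y(\xi)=\Delta_\omega(\xi)^{-1}\sum_{s\in W_\omega}\sgn(s)e^{i\langle y,s\xi\rangle}$. Near $p$ we obtain
$$
u=\pm B\int_{V-i\eta}\frac{\Delta_\omega^2}{\Delta_U^2}\,I^\omega_{y_1}I^\omega_{y_2}I^\omega_{y_3}\,\dd\xi,\qquad B\coloneqq\prod_jb_{w_j}(-i\partial_{y_j}).
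$$
The operator $A\coloneqq\Delta_U(-i\partial_{y_1})^2$ multiplies the integrand by $\Delta_U^2$, which makes it entire. We move the contour back to $V$ and integrate in the direction $\omega$. This gives, near $p$,
\begin{equation}\label{localPDE}
Au=\pm2\pi\,B\big(\delta(\Phi)\,\kappa^\omega(y')\big).
\end{equation}

In the coordinates $y_j$ we have $\dd\Phi=(\omega,\omega,\omega)$. Every root occurring in $\Delta_U$ or in $b_{w_j}$ is positive on $\omega$. Hence the hyperplane $\Phi=0$ is non-characteristic for $A$ and $B$, whose orders are $2d$ and $\ell$. The right hand side of \eqref{localPDE} is therefore a non-zero multiple of $\delta^{(\ell)}(\Phi)\kappa^\omega(y')$, plus terms with lower derivatives of $\delta(\Phi)$. In particular, $u$ is non-zero in every neighborhood of $p$.

Lemma~\ref{reduce} now gives (1) and $\ell\geq d$. If $\ell=d$, it also gives $\Delta_\omega\sigma_{w_1}\sigma_{w_2}\sigma_{w_3}\neq0$ in $H$, which proves (2).

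Under the assumption of (3), $u=P\kappa$ is supported on $\Phi=0$ near $p$. It is then a finite sum $\sum_{m\leq M}\delta^{(m)}(\Phi)u_m$, with $M\geq0$ and $u_M\neq0$. The highest derivative of $\delta(\Phi)$ in $Au$ has order $M+2d$, so $\ell=M+2d\geq2d$.
\end{proof}

\begin{corollary}\label{onesided}
If $p$ lies on a wall and $\kappa$ vanishes near $p$ on one side of it, then $p$ is not an interior point of $\Gamma$.
\end{corollary}
\begin{proof}
Let $(\bw,\omega)$ be the wall, and let $w_\omega$ be the longest element of $W_\omega$. Put $\omega^*=-w_0\omega$ and $w_j^*=w_jw_\omega w_0$. Then $w_j^*\in W^{\omega^*}$, and
$$
d_{\omega^*}=d_\omega,\qquad\ell(\bw^*)=3d_\omega-\ell(\bw),\qquad\Phi_{\bw^*,\omega^*}=-\Phi_{\bw,\omega}.
$$
The isometry $w_0w_\omega$ maps the positive roots of $W_\omega$ onto those of $W_{\omega^*}$, and it maps $w_j^{-1}a_j$ to $(w_j^*)^{-1}a_j$. So $p$ also lies on the wall $(\bw^*,\omega^*)$.

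Exchanging the two walls if necessary, we may assume that $\kappa$ vanishes on the side $\Phi_{\bw^*,\omega^*}>0$. Part (3) of Proposition~\ref{wall} gives $\ell(\bw^*)\geq2d_\omega$, that is $\ell(\bw)\leq d_\omega$. By part (2), $(\bw,\omega)$ is a Schubert datum. Thus one of the inequalities defining $\Gamma$ is an equality at $p$.
\end{proof}

\section{Analyticity away from the walls}\label{sec4}

We return to an arbitrary multiplicity $k\geq0$, with $W$ essential and $n\geq1$. Let $Z$ be the union of the $W$-orbits of the fundamental weights. For $\zeta\in Z$, we let its stabilizer $W_\zeta$ act on the whole of $V$, with the restricted multiplicity. We write $R_\zeta$, $T^\zeta_\eta$, $\dd m_\zeta$ and $K^\zeta$ for the corresponding objects.

\begin{proposition}\label{analytic}
Let $\cR\subset V^3$ be a closed $W^3$-invariant set that contains $\supp K^\zeta$ for all $\zeta\in Z$. Then $K$ is analytic outside $\cR$.
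\end{proposition}

The idea is that, at large frequencies in a cone around $\zeta$, the Dunkl system of $W$ is a small analytic perturbation of that of $W_\zeta$. Define
$$
U_\zeta\coloneqq\{\alpha\in R\mid\langle\alpha,\zeta\rangle>0\},\qquad
O_\zeta\coloneqq\{\xi\in V\mid\langle\alpha,\xi\rangle>0\text{ for all }\alpha\in U_\zeta\}.
$$
The open cone $O_\zeta$ is $W_\zeta$-invariant. A non-zero point of $C$ has a positive coordinate on some fundamental weight $\omega$, and then it belongs to $O_\omega$. Hence the $O_\zeta$ cover $V\setminus\{0\}$. On $O_\zeta$ we have $\dd m=\mu\,\dd m_\zeta$, where $\mu=\prod_{\alpha\in U_\zeta}\langle\alpha,\cdot\rangle^{2k(\alpha)}$ is analytic and homogeneous.

\subsection{Concentration of the parabolic transform}
In the rest of this section, the Dunkl transform and its inverse are those of $W_\zeta$, while $e_x$ is still the kernel of $W$. Put $\nu=n+2\sum_{\alpha\in R_+}k(\alpha)$. Given $\lambda>0$, we use the norms
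$$
|a|_j\coloneqq\max_{0\leq i\leq j}\lambda^{-i}\sup_V\|D^ia\|,
$$
where $\|D^ia\|$ is the norm of the $i$-th derivative as a multilinear form.

\begin{lemma}\label{concentrate}
Let $Q\subset O_\zeta$ be compact and $W_\zeta$-invariant. There is a constant $B\geq1$ with the following property. Let $t\geq1$, let $M\geq1$ be an integer, let $\lambda\geq BM/t$, and let $a$ be smooth and supported in $tQ$. Then $|\mu a|_M\leq Bt^\nu|a|_M$, and for all $x,y\in V$,
$$
\big|(a\,e_x)^\vee(y)\big|\leq B\,t^\nu\bigg(\frac{B\lambda}{\dist(y,Wx)}\bigg)^M|a|_M .
$$
\end{lemma}
\begin{proof}
The constants $B_1,B_2,B_3$ below depend only on $R$, $k$ and $Q$, and $B$ is taken large compared to them.

Let $h$ be one of the functions $\mu$ and $\langle\alpha,\cdot\rangle^{-1}$, $\alpha\in U_\zeta$, and let $r$ be its degree of homogeneity. Cauchy's estimates give $\|D^ih\|\leq B_1t^r\,i!\,(B_1/t)^i$ on $tQ$. If $B\geq2B_1$, Leibniz's rule gives, for $j\leq M$,
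$$
|ha|_j\leq B_1t^r|a|_j\sum_{i\geq0}\Big(\frac{B_1M}{\lambda t}\Big)^i\leq2B_1t^r|a|_j .
$$
This proves the first claim. Since $1/t\leq\lambda$, it also gives $|a/\langle\alpha,\cdot\rangle|_j\leq2B_1\lambda|a|_j$.

For a unit vector $\eta$ we have $|\partial_\eta a|_{j-1}\leq\lambda|a|_j$. For $\beta\in R_\zeta$,
$$
\delta_\beta a(\xi)=\int_0^1(\partial_\beta a)\big(\xi-s\langle\beta,\xi\rangle\beta\big)\,\dd s ,
$$
and the linear maps $\xi\mapsto\xi-s\langle\beta,\xi\rangle\beta$ have norm at most $1$. Hence $|\delta_\beta a|_{j-1}\leq\sqrt2\,\lambda|a|_j$. All these operations preserve the condition of being supported in $tQ$.

We now split the equation $T_\eta e_x=-i\langle x,\eta\rangle e_x$ according to $R_\zeta$ and $U_\zeta$. Using $\delta_\beta(af)=a\,\delta_\beta f+(\delta_\beta a)\,f\circ s_\beta$, we obtain
\begin{multline}\label{system}
\big(T^\zeta_\eta+i\langle x,\eta\rangle\big)(a\,e_x)=(\partial_\eta a)\,e_x+\sum_{\beta\in R_\zeta\cap R_+}k(\beta)\langle\beta,\eta\rangle\,(\delta_\beta a)\,e_{s_\beta x}\\
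-\sum_{\alpha\in U_\zeta}k(\alpha)\langle\alpha,\eta\rangle\,\frac{a}{\langle\alpha,\cdot\rangle}\,\big(e_x-e_{s_\alpha x}\big).
\end{multline}
By (D2), the inverse transform of the left hand side at $y$ is $-i\langle y-x,\eta\rangle(a\,e_x)^\vee(y)$.

Fix $y\notin Wx$. Let $\Sigma_j$ be the supremum of $|(a\,e_{x'})^\vee(y)|$ over all $x'\in Wx$ and all smooth $a$ supported in $tQ$ with $|a|_j\leq1$. We apply \eqref{system} to $x'$, with $\eta$ the unit vector along $y-x'$. The bounds above give
$$
\dist(y,Wx)\,\Sigma_j\leq B_2\lambda\,\Sigma_{j-1},\qquad1\leq j\leq M .
$$
Finally $\Sigma_0\leq B_3t^\nu$ by (D1), and the lemma follows.
\end{proof}

\subsection{Proof of Proposition~\ref{analytic}}
Fix $p_0\notin\cR$. Choose $\varepsilon\in(0,1)$ such that no point of $\cR$ has its three components within $3\varepsilon$ of those of $p_0$. Let $Q_\zeta$ and $L_0$ be given by Lemma~\ref{cutoffs}, and let $B$ be a constant of Lemma~\ref{concentrate} valid for all the $Q_\zeta$. We put
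$$
L=\max(L_0,B),\qquad\delta=\frac{\varepsilon}{eBL},\qquad\lambda=L\delta ,
$$
so that $B\lambda=\varepsilon/e$. Lemma~\ref{cutoffs} provides a partition of unity $1=\vartheta+\sum_{j>j_0}\sum_\zeta\chi_{j,\zeta}$ and auxiliary cutoffs $\chi'_{j,\zeta}$.

Inserting the partition in \eqref{defK}, we write the density of $K$ as a series that converges in the sense of distributions. Its terms are the entire function coming from $\vartheta$ and the entire functions
$$
K_{j,\zeta}(p)\coloneqq\int\chi_{j,\zeta}\,e_{x_1}e_{x_2}e_{x_3}\,\dd m,\qquad p=(x_1,x_2,x_3).
$$
It suffices to show that the series converges uniformly on a complex neighborhood of $p_0$. We put $t=2^j$ and $M=\lfloor\delta t\rfloor$, and we assume that $j$ is large. Below, $\Pi(t)$ stands for a constant times a power of $t$, independent of $j$ and $p$.

$\bullet$ \emph{Real points.} Let $p$ be real, with $|p-p_0|\leq\varepsilon$. We have $K_{j,\zeta}(p)=\int f_1f_2f_3\,\dd m_\zeta$, where
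$$
f_1=\mu\chi_{j,\zeta}\,e_{x_1},\qquad f_2=\chi'_{j,\zeta}\,e_{x_2},\qquad f_3=\chi'_{j,\zeta}\,e_{x_3}.
$$
Since $\lambda\geq BM/t$ and $|\chi_{j,\zeta}|_M,|\chi'_{j,\zeta}|_M\leq2$, Lemma~\ref{concentrate} gives
\begin{equation}\label{tail}
|f_l^\vee(y)|\leq\Pi(t)\,e^{-M}\Big(\frac{\varepsilon}{\dist(y,Wx_l)}\Big)^M .
\end{equation}

Let $\rho_l$ be a smooth function with values in $[0,1]$, equal to $1$ within distance $\varepsilon$ of $Wx_l$ and supported within distance $2\varepsilon$ of it. Define $g_l$ by $g_l^\vee=\rho_lf_l^\vee$. The product of the supports of the $\rho_l$ misses $\cR$, hence it misses $\supp K^\zeta$. By \eqref{Kgamma} for $W_\zeta$,
$$
\int g_1g_2g_3\,\dd m_\zeta=0 .
$$

By \eqref{tail} and unitarity, $\|f_l-g_l\|_2\leq\Pi(t)e^{-M}$, with norms taken for $\dd m_\zeta$. The $L^2$ and $L^\infty$ norms of $f_l$ and $g_l$ are at most $\Pi(t)$. For the last of these, we use that $\|g_l\|_\infty$ is bounded by a constant times $\|\rho_lf_l^\vee\|_1$, hence by a constant times $\|f_l\|_2$. Replacing the $f_l$ by the $g_l$ one at a time, we conclude that
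\begin{equation}\label{realbound}
|K_{j,\zeta}(p)|\leq\Pi(t)\,e^{-\delta t}.
\end{equation}

$\bullet$ \emph{Complex points.} By (D1), there is a constant $B'$ such that $|K_{j,\zeta}(p)|\leq\Pi(t)e^{B't|\operatorname{Im}p|}$ for all complex $p$. Take a real $p'$ with $|p'-p_0|\leq\varepsilon/2$ and a real unit vector $v$. We apply the two-constants theorem to $s\mapsto K_{j,\zeta}(p'+sv)$ on the half-disc $|s|<\varepsilon/2$, $\operatorname{Im}s>0$.

This function satisfies \eqref{realbound} on the diameter, and it is bounded by $\Pi(t)e^{B'\varepsilon t}$ on the arc. The harmonic measure of the arc at $s=i\tau$ tends to $0$ with $\tau$. Hence there is $\tau_0>0$, independent of $j$, $p'$ and $v$, such that
$$
|K_{j,\zeta}(p'+i\tau v)|\leq\Pi(t)\,e^{-\delta t/2},\qquad0\leq\tau\leq\tau_0 .
$$
These bounds are summable over $t=2^j$, which proves the proposition. \qed

\section{The support for any finite reflection group}\label{sec5}

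\subsection{Induction on the rank}
We put $\widetilde\Gamma\coloneqq W^3\cdot\Gamma$. A \emph{cell} is a connected component of the complement, in the interior of $\Gamma$, of all the hyperplanes $\Phi_{\bw,\omega}=0$. There are finitely many cells, and they are convex.

\begin{theorem}\label{induction}
Let $W$ be essential. Then:
\begin{enumerate}
\item[(A)] for every $k\geq0$, we have $\supp K\subset\widetilde\Gamma$, and $K$ is analytic on the $W^3$-translates of each cell;
\item[(B)] $\Omega\cap\supp\kappa=\Omega\cap\Gamma$.
\end{enumerate}
\end{theorem}
\begin{proof}
The theorem is trivial in rank zero. We assume that $n\geq1$ and that it holds in rank $n-1$. For a fundamental weight $\omega$, let $\Gamma_\omega$ be the Horn cone of $W_\omega$ acting on $V$. It consists of the triples with $\sum_j\langle y_j,\omega\rangle=0$ whose projection to $(\omega^\perp)^3$ lies in the Horn cone of $W_\omega$ acting on $\omega^\perp$. Put
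$$
\cR\coloneqq W^3\cdot\bigcup_\omega\Gamma_\omega .
$$
By (A) for the groups $W_\omega$ and Proposition~\ref{analytic}, $K$ is analytic outside $\cR$. By \eqref{Kkappa}, $\kappa$ is analytic on $\Omega\setminus\cR$.

$\bullet$ \emph{Every point of $\Omega\cap\cR$ lies on a wall.} Such a point has the form $a_j=w_jy_j$, with $(y_1,y_2,y_3)\in\Gamma_\omega$. The $y_j$ are regular and dominant for $W_\omega$, so $w_j\in W^\omega$. We have $\Phi_{\bw,\omega}(p)=0$, and $y'\in\supp\kappa^\omega$ by (B) for $W_\omega$. This proves the claim. In particular $\cR$ misses the cells, which gives the second half of (A).

$\bullet$ \emph{We have $\cR\subset\widetilde\Gamma$.} By the previous step, Proposition~\ref{wall} and Corollary~\ref{necessary}, the triples of regular points in $\cR$ belong to $\widetilde\Gamma$. By Corollary~\ref{necessary} for $W_\omega$ (trivially in rank zero), the convex cone $\Gamma_\omega$ has non-empty interior in the hyperplane $\sum_j\langle y_j,\omega\rangle=0$. No form $\langle\alpha,y_j\rangle$ vanishes identically on this hyperplane. So triples of regular points are dense in $\cR$, and the claim follows since $\widetilde\Gamma$ is closed.

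$\bullet$ \emph{Proof of }(A). Let $p\in\Omega\setminus\Gamma$, and let $(\bw,\omega)$ be a Schubert datum with $\Phi_{\bw,\omega}(p)<0$. The convex open set $G=\Omega\cap\{\Phi_{\bw,\omega}<0\}$ misses $\widetilde\Gamma$. So $K$ is analytic on each of its $W^3$-translates.

Some term $\langle a_j,w_j\omega\rangle$ is negative. Multiplying this $a_j$ by a large number, we stay in $G$ and we reach a point where $|a_j|$ exceeds the sum of the two other norms. The distribution $K$ vanishes near this point and near its translates. Therefore it vanishes on $W^3\cdot G$.

We have shown that $K$ vanishes near all triples of regular points outside $\widetilde\Gamma$. These are dense in the complement of $\widetilde\Gamma$, where $K$ is analytic. Hence $\supp K\subset\widetilde\Gamma$.

$\bullet$ \emph{Proof of }(B). The function $\kappa$ is analytic on each cell. It is non-zero on $\Omega$ and vanishes on $\Omega\setminus\Gamma$, so it is non-zero on some cell. Suppose that it vanishes identically on another one.

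Following a generic segment in the interior of $\Gamma$, we find two adjacent cells such that $\kappa$ vanishes identically on exactly one of them. Let $p$ be a point of their common facet which is interior to $\Gamma$ and lies on only one hyperplane of the arrangement. Then $\kappa$ is not analytic at $p$, so $p\in\cR$, and $p$ lies on a wall. The hyperplane of this wall is the one separating the two cells, which contradicts Corollary~\ref{onesided}.

Thus $\kappa$ is a non-zero analytic function on every cell. Together with Corollary~\ref{necessary}, this proves (B).
\end{proof}

\subsection{Proof of Theorem~\ref{main}}
We may assume that $W$ is essential. Suppose that $(x,y,-z)\notin\widetilde\Gamma$, and let $h$ be a test function supported close to $-z$. By (D3), the function $(x',y')\mapsto\langle\gamma_{x',y'},h(-\,\cdot)\rangle$ is continuous. By \eqref{Kgamma} and (A), it vanishes almost everywhere near $(x,y)$, hence at $(x,y)$. This proves the first part.

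For each cell, (B) and \eqref{Kkappa} allow us to choose a test function $\varphi$, supported in the cell, with $\langle K^W,\varphi\rangle\neq0$ at $k\equiv1$. The number $\langle K^W,\varphi\rangle$ is holomorphic in $k$ for $\operatorname{Re}k>0$. Indeed, the inner integral in \eqref{defK} is holomorphic in $k$ by (D5). It decreases rapidly in $\xi$, locally uniformly in $k$, as we see by applying powers of the Dunkl Laplacian to the symmetrization of $\varphi$, which is supported on regular points. We let $N(k)$ be the product of these numbers over all cells. We can take the $\varphi$ real, and then $N$ is real for real $k$.

If $N(k)\neq0$, the density of $K^W$ is a non-zero analytic function on each cell, so its zero set has measure zero. By Fubini's theorem, for almost every $(a_1,a_2)\in C^2$, it does not vanish identically on any non-empty fiber of a cell over $(a_1,a_2)$. By \eqref{Kgamma} and continuity, its restriction to such a fiber is a constant times the density of the reflected distribution $\gamma^W_{a_1,a_2}(-\,\cdot)$ with respect to $\dd m$.

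Unless $(a_1,a_2)$ lies on the boundary of the projection of $\Gamma$, which is a null set, these fibers are dense in the fiber of $\Gamma$. The second part follows by $W$-invariance. \qed

\subsection{Examples}

\begin{example}\label{exAAS}
If $u$ is the longest element of $W^\omega$, then $(1,1,u)$ and its permutations are Schubert data, and $u\omega=w_0\omega$. Since $(-z)^+=-w_0z^+$, every $z\in\supp\gamma_{x,y}$ satisfies
$$
x^++w_0y^+\preccurlyeq z^+,\qquad y^++w_0x^+\preccurlyeq z^+,\qquad z^+\preccurlyeq x^++y^+
$$
in the dominance order. These are the bounds of \cite[Theorem 5.1(ii)]{AAS10}, now without the crystallographic assumption.
\end{example}

\begin{example}
Let $W=I_2(m)$. The set $W^\omega$ has one element $u_l$ of each length $l=0,\dots,m-1$. The $W_\omega$-invariant part of $H$ is $\mathbb R[X]/(X^m)$, with $X=\langle\omega,\cdot\rangle$, so $\sigma_{u_l}$ is a non-zero multiple of $X^l$. Therefore $\Gamma$ is defined by
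$$
\langle a_1,u_{l_1}\omega\rangle+\langle a_2,u_{l_2}\omega\rangle+\langle a_3,u_{l_3}\omega\rangle\geq0,\qquad l_1+l_2+l_3=m-1,
$$
for the two fundamental weights $\omega$.
\end{example}

\begin{example}
For $W=S_n$ and $k=\beta/2$, the distribution $\gamma^W_{x,y}$ defines the $\beta$-addition of two spectra \cite{GM20}. For every $\beta>0$, it is supported on the spectra of sums of two Hermitian matrices with spectra $x$ and $y$.
\end{example}

\begin{remark}
For $H_3$ and $H_4$ at $k=1$, part (B) describes by linear inequalities the support of the positive measures that \cite{BBO09} obtains from continuous crystals, for almost every $(x,y)$. The convexity of this support is a consequence of the proof, and it was not used.
\end{remark}

\appendix

\section{A partition of unity}\label{app}

The construction below uses Ehrenpreis cutoffs, as in \cite[Theorem 1.4.2 and Section 8.4]{Ho90}.

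\begin{lemma}\label{cutoffs}
There are compact $W_\zeta$-invariant sets $Q_\zeta\subset O_\zeta$ and a constant $L_0$ with the following property. For every $\delta\in(0,1)$ there are an integer $j_0\geq0$, a function $\vartheta\in C_c^\infty(V)$, and smooth functions $\chi_{j,\zeta}$, $\chi'_{j,\zeta}$ supported in $2^jQ_\zeta$, for $j>j_0$, such that:
\begin{enumerate}
\item $1=\vartheta+\sum_{j>j_0}\sum_\zeta\chi_{j,\zeta}$, and $\chi'_{j,\zeta}=1$ on $\supp\chi_{j,\zeta}$;
\item $\|D^i\chi_{j,\zeta}\|$ and $\|D^i\chi'_{j,\zeta}\|$ are at most $2(L_0\delta)^i$ for $0\leq i\leq\delta2^j$.
\end{enumerate}
\end{lemma}
\begin{proof}
Partition $V\setminus\{0\}$ into measurable cones $G_\zeta$ such that $\overline{G_\zeta}\setminus\{0\}\subset O_\zeta$. Put $A_\zeta=\overline{G_\zeta}\cap\{1/4\leq|\xi|\leq2\}$. Choose $r\leq1/8$ and compact $W_\zeta$-invariant sets $Q_\zeta\subset O_\zeta$ containing the closed $3r$-neighborhood of $A_\zeta$. Choose $j_0$ with $\delta2^{j_0}\geq1$.

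Fix a smooth probability density $\psi$ supported in the unit ball, and let $C_0=\|\nabla\psi\|_{L^1}$. For $j\geq j_0$, put $N_j=\lceil\delta2^{j+1}\rceil$. Let $\phi_j$ be the convolution of $N_j$ copies of $\psi$, each rescaled to radius $r2^j/N_j$. It is supported in the ball of radius $r2^j$. Placing each derivative on a different factor, we get, for any measurable set $X$,
$$
\|D^i(\mathbf 1_X*\phi_j)\|\leq\Big(\frac{C_0N_j}{r2^j}\Big)^i\leq\Big(\frac{3C_0\delta}{r}\Big)^i,\qquad i\leq N_j .
$$

Let $\vartheta_j=\mathbf 1_{\{|\xi|\leq2^j\}}*\phi_j$, and let $A'_\zeta$ be the closed $2r$-neighborhood of $A_\zeta$. We set
$$
\vartheta=\vartheta_{j_0},\qquad\chi_{j,\zeta}=(\vartheta_j-\vartheta_{j-1})\,(\mathbf 1_{G_\zeta}*\phi_j),\qquad\chi'_{j,\zeta}=\mathbf 1_{2^jA'_\zeta}*\phi_j .
$$
The sum in (1) telescopes. The support of $\chi_{j,\zeta}$ lies within distance $r2^j$ of $2^jA_\zeta$, where $\chi'_{j,\zeta}=1$. Both functions are supported in $2^jQ_\zeta$. Since $N_{j-1}\geq\delta2^j$, Leibniz's rule gives (2) with $L_0=6C_0/r$.
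\end{proof}

\end{document}
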